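# One tile and a domino: a short proof of the Greenfeld–Tao two-tile theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Greenfeld and Tao proved that translational tiling of a set $\mathbb Z^2\times E_0\subseteq\mathbb Z^2\times G_0$ by two tiles can be undecidable, where $G_0$ is a finite abelian group. We replace their chain of reductions by a single half-page construction, in which $G_0$ is cyclic and one tile is a domino. By a separate elementary argument we also show that tiling $\mathbb Z^2$ itself by translates of two tiles is undecidable, a case recently listed as open.

## 1. Introduction

A *tile* in an abelian group $G$ is a finite non-empty subset, not necessarily connected. Tiles $P_1,\dots,P_k$ *tile* a set $E\subseteq G$ if there are sets $A_1,\dots,A_k\subseteq G$ such that the translates $a+P_i$ (for $1\le i\le k$ and $a\in A_i$) partition $E$. The tiling is *periodic* if every $A_i$ is invariant under a subgroup of finite index. We write $\mathbb Z_N=\mathbb Z/N\mathbb Z$, and all intervals are intervals of integers. We assume that ZFC is consistent.

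The main theorem of [5] is the following.

**Theorem 1** (Greenfeld–Tao [5, Theorem 1.8]). *There are an explicit finite abelian group $G_0$, a set $E_0\subseteq G_0$ and two tiles $F_1,F_2\subset\mathbb Z^2\times G_0$ such that the statement "$F_1,F_2$ tile $\mathbb Z^2\times E_0$" can be neither proved nor refuted in ZFC. Moreover, such tilings exist, and none of them is periodic.*

We start from the same classical input as [5], and use no other result about tilings. Recall that Wang tiles are unit squares with coloured edges, to be placed on $\mathbb Z^2$ so that touching edges have the same colour.

**Input** (Berger [1] for (a), Golomb [4] for (b)). *From a Turing machine one can compute (a) a finite set of Wang tiles and (b) a finite list of tiles in $\mathbb Z^2$, each of which tiles the plane if and only if the machine does not halt on the empty input.*

Here the number of tiles is unbounded. The content of Theorem 1 is the reduction to two tiles.

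### Previous work

The proof in [5, §§3–8] passes through local Boolean constraints, antipode-avoiding constraints, linear equations, functional equations on a Hamming cube, general functional equations, and systems of tiling equations, which are finally merged into one equation. Several later papers strengthen the result.

- Greenfeld and Tao [6] obtained one tile, using a Sudoku construction based on two primes. Building on this, Demaine and Langerman [3] obtained one connected tile in $\mathbb Z^3$.
- Kim [7] obtained two connected tiles in $\mathbb Z^3$. This is the most direct earlier argument that I know. It first proves that an auxiliary "cyclic triomino problem" is undecidable. It then encodes that problem by blockers, towers and a brick whose copies must be forced to align.
- For the whole of $\mathbb Z^2$, Ollinger's eleven tiles [9] were reduced in stages to four by Yang and Zhang [11], and to three by the MIT–ULB CompGeom Group [8]. The latter also treat two tiles on a periodic subset of the plane, through periodic satisfiability problems. The case of two tiles on all of $\mathbb Z^2$ is the only entry marked open in [3, Table 1].

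### What is new

Our proof of Theorem 1 consists of the following reduction.

**Theorem 2.** *From any finite list of tiles in $\mathbb Z^2$ one can compute an integer $N$, a set $E_0\subseteq\mathbb Z_N$ and a tile $F\subset\mathbb Z^2\times\mathbb Z_N$ with the following property. The given tiles tile $\mathbb Z^2$ if and only if $F$ and the domino $Q=\{(0,0)\}\times\{0,1\}$ tile $\mathbb Z^2\times E_0$.*

The proof has no intermediate problem and no alignment or rigidity argument. We never need to know where the copies of $F$ lie, because one horizontal cross-section of any tiling is already a tiling by the original tiles.

Sections 2 and 3 contain the complete proof of Theorem 1. They also give its algorithmic form and its $\mathbb Z^d$ form [5, Remark 1.12 and Theorem 1.9]. We do not treat the separate nonabelian result of [5].

Section 4 is not needed for Theorem 1. It settles the open planar case.

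**Theorem 3.** *From any finite set of Wang tiles one can compute two tiles in $\mathbb Z^2$, one of which has six cells, that tile $\mathbb Z^2$ if and only if the Wang tiles tile the plane. Hence tiling $\mathbb Z^2$ by translates of two tiles is algorithmically undecidable, and Theorem 1 holds with $G_0$ trivial.*

Both the number of tiles and the dimension are optimal: the problem is decidable for one tile in $\mathbb Z^2$ [2] and for any number of tiles in $\mathbb Z$ [5, §2]. Theorem 3 also answers the questions in [5, §12.3] of how small $G_0$ can be and whether it can be fixed. Our two planar tiles are disconnected.

**Borrowed ideas.** Storing all the given tiles in one tile, whose position selects among them, goes back to Ollinger [9]. Exponential spacing and small filler tiles appear in the work of Yang and Zhang [11, 12]. Kim [7] uses a thickened domino as a filler, encodes symbols by heights subject to shift-invariant rules, and forms Minkowski sums with a rigid tile. The keys and locks of Section 4 descend from Golomb's bumps and dents [4].

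## 2. Proof of Theorem 2

We stack all the given tiles into one tile $F$. Raising $F$ brings any chosen tile to height $0$. Dominoes fill the space around the other tiles of the stack, but cannot reach height $0$.

**Preparation.** Choose $L$ so that each given tile fits in an $L\times L$ square. List each tile $L^2$ times, once for each coset of $L\mathbb Z^2$, and call the resulting list $P_1,\dots,P_k$. Sort the translation vectors of a tiling by their cosets. This shows that if there is any tiling of $\mathbb Z^2$, then there is one in which each $A_i$ lies in a single coset. For such a tiling,

$$\text{for all } i,j, \text{ the sets } a+P_j\ \ (a\in A_i) \text{ are pairwise disjoint.}\tag{$*$}$$

**Construction.** Let $N=5^{k+1}$. By uniqueness of base-5 expansions, the differences $5^i-5^j$ with $1\le i,j\le k$ and $i\ne j$ are distinct non-zero multiples of $5$ in $\mathbb Z_N$. So the blocks

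$$I_{ij}=5^i-5^j+\{0,1,2,3\}\subset\mathbb Z_N\qquad(i\neq j)$$

are disjoint from each other and from $\{-1,0,1,2,3\}$. Put

$$F=\bigcup_{j=1}^k P_j\times\{-5^j,\ 3-5^j\},\qquad\quad E_0=\{0,3\}\cup\bigcup_{i\ne j}I_{ij}.$$

**Suppose $F$ and $Q$ tile $\mathbb Z^2\times E_0$.** Since $\pm1\notin E_0$, no domino meets the plane $\mathbb Z^2\times\{0\}$. This plane is therefore partitioned by its intersections with copies of $F$. Each non-empty intersection is a translate of some $P_j$. So $P_1,\dots,P_k$ tile $\mathbb Z^2$.

**Suppose $P_1,\dots,P_k$ tile $\mathbb Z^2$.** Take a tiling satisfying $(*)$. For each $i$ and each $a\in A_i$, place the copy $F+(a,5^i)$. It consists of the pieces

$$(a+P_j)\times\{5^i-5^j,\ 5^i-5^j+3\},\qquad j=1,\dots,k.$$

Taken over all copies, the pieces with $j=i$ partition $\mathbb Z^2\times\{0,3\}$. For fixed $i\ne j$, the pieces lie in $\mathbb Z^2\times I_{ij}$ and are disjoint by $(*)$, and no other piece enters that set.

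Thus in each four-cell column $\{x\}\times I_{ij}$, either exactly the two end cells are covered or no cell is. Complete the column with one domino in the first case and two in the second. This tiles $\mathbb Z^2\times E_0$. ∎

## 3. Proof of Theorem 1

This step is standard. By the Gödel–Rosser theorem [10], there is an explicit Turing machine whose non-halting can be neither proved nor refuted in ZFC. Apply Input (b) to this machine, and then Theorem 2. Set $G_0=\mathbb Z_N$, $F_1=F$ and $F_2=Q$.

Both reductions are theorems of ZFC. So ZFC proves that $F_1,F_2$ tile $\mathbb Z^2\times E_0$ if and only if the machine does not halt. The tiling statement is therefore independent of ZFC.

The last sentence of Theorem 1 follows by Wang's argument (see [1]). If there were no tiling, then by compactness some finite part of $\mathbb Z^2\times E_0$ could not be covered by disjoint translates lying in $\mathbb Z^2\times E_0$. A finite check would then refute the statement in ZFC. If there were a periodic tiling, a finite check would prove it. ∎

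**Other forms of the theorem.** Input (b) and Theorem 2 show directly that no algorithm decides the two-tile problem.

For the $\mathbb Z^d$ form, read the heights in Section 2 as integers. Then the given tiles tile $\mathbb Z^2$ if and only if $F$ and $Q$ tile the periodic set $\mathbb Z^2\times(E_0+N\mathbb Z)\subset\mathbb Z^3$. Indeed, the heights $\pm1$ are still missing, and the tiling constructed above can be repeated with vertical period $N$. This proves [5, Theorem 1.9] with $d=3$.

## 4. Two tiles in the plane

We now prove Theorem 3. We first express Wang tiling as constraints on the differences of an integer-valued function. The values of this function will be the positions of sliding locks, and a parity argument will force the locks to be present.

### 4.1. Difference constraints

Fix a non-empty finite set of Wang tiles. Take nine copies of each, and label all the copies by distinct powers $4,4^2,4^3,\dots$. Let $W$ be the set of labels and let $M=\max W$. By uniqueness of base-4 expansions, a sum of two or three elements of $W$ determines its terms up to order. In particular, a non-zero difference $w'-w$ determines $w$ and $w'$.

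Let $h_1,\dots,h_{24}$ be the non-zero vectors of $[-2,2]^2$, with $h_1=(1,0)$ and $h_2=(0,1)$. Let $\Delta_i$ be the set of differences $w'-w$ of distinct labels, where for $i=1,2$ we also require that tile $w'$ at position $h_i$ matches tile $w$ at the origin. Thus

$$\Delta_i\subset 4\mathbb Z\cap(-M,M).$$

Call $f:\mathbb Z^2\to\mathbb Z$ *admissible* if $f(n+h_i)-f(n)\in\Delta_i$ for all $n$ and $i$.

**Lemma 4.** *If there is a Wang tiling, then there is an admissible function with values in $W$. If there is any admissible function, then there is a Wang tiling.*

*Proof.* Given a Wang tiling, use at position $n$ the copy indexed by $n\bmod 3\in\mathbb Z_3^2$. The labels form an admissible function, because no $h_i$ lies in $3\mathbb Z^2$.

Conversely, let $f$ be admissible. Call the sets $c+W$ and $c-W$, for $c\in\mathbb Z$, *rulers*. Two different rulers share at most two points. Indeed, a non-zero integer is a difference of two labels in at most one way, and an integer is an ordered sum of two labels in at most two ways.

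The nine values of $f$ on a $3\times3$ square are distinct. We claim that they lie on a ruler. Let $t$ be one of them. Each of the other eight has the form $t+a-b$ with $a\ne b$ in $W$. Two of these, $t+a-b$ and $t+a'-b'$, differ by some $a''-b''$ with $a'',b''\in W$. Hence

$$a+b'+b''=a'+b+a''.$$

If $a\ne a'$ and $b\ne b'$, then the two terms $a,b'$ on the left must both be matched with the single term $a''$ on the right, which is impossible. So any two of the eight pairs $(a,b)$ agree in a coordinate. It follows that they all have the same $b$ or all have the same $a$. The nine values then lie on $(t-b)+W$ or on $(t+a)-W$, respectively. This proves the claim.

Two squares that differ by a unit step share six values, so they have the same ruler. Thus all values of $f$ lie on one ruler. If it is $c+W$, put $g(n)=f(n)-c$. If it is $c-W$, put $g(n)=c-f(-n)$. In both cases $g$ is admissible and takes values in $W$. Since a non-zero difference of labels determines both labels, the conditions for $i=1,2$ say that $g$ is a Wang tiling. ∎

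### 4.2. The two tiles

Let $p=201M+1$, an odd number. For $n\in\mathbb Z^2$ and $z\in\mathbb Z$ write

$$\langle n,z\rangle=n_1(p,1)+n_2(0,3)+(z,0)\in\mathbb Z^2 .$$

Define $\chi:\mathbb Z^2\to\mathbb Z_{3p}$ by $\chi(x_1,x_2)=x_1-px_2$. Its kernel has basis $(p,1),(0,3)$, and $\chi(\langle n,z\rangle)=z \bmod 3p$. Hence the horizontal *segments*

$$S_n=\{\langle n,z\rangle:-p\le z<2p\},\qquad n\in\mathbb Z^2,$$

partition $\mathbb Z^2$. Put $c_i=4Mi$ and

$$B=[0,200M]\setminus\bigcup_{i=1}^{24}\bigl(c_i+\Delta_i+\{0,1\}\bigr).$$

This is an interval with disjoint two-cell *holes*. The holes of index $i$ lie in $(c_i-M,c_i+M)$. Since $B$ contains $0$ and $[100M,200M]$, we have

$$B-B=[-200M,200M].\tag{1}$$

Define three subsets of $\mathbb Z^2$:

$$K=\langle 0,B\rangle\cup\bigcup_{i=1}^{24}\bigl\langle -h_i,\{c_i,c_i+1\}\bigr\rangle,$$

$$D=\{(0,0),(1,0)\},\qquad R=\{(0,0),(p,0),(0,1)\}.$$

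We call $\langle0,B\rangle$ the *lock* of $K$, and the other 24 pieces its *keys*.

**The two tiles of Theorem 3 are $K+R$ and $D+R$.**

Both sums are direct, since $\chi(K)$ and $\chi(D)$ lie in $[0,p)$ while $\chi(R)=\{0,p,-p\}$. In particular, $D+R$ has six cells.

Call $\Sigma\subset\mathbb Z_{3p}$ a *transversal* if it contains exactly one element of each residue class modulo $p$.

**Lemma 5.** *The tiles $K+R$ and $D+R$ tile $\mathbb Z^2$ if and only if $K$ and $D$ tile $\chi^{-1}(\Sigma)$ for some transversal $\Sigma$.*

*Proof.* Since the sums are direct, $K+R$ and $D+R$ tile $\mathbb Z^2$ exactly when $K$ and $D$ tile some set $E$ such that the translates $x+R$, $x\in E$, partition $\mathbb Z^2$. With $u=(p,0)$ and $v=(0,1)$, this condition on $E$ reads:

$$\text{for every } y\in\mathbb Z^2,\ \text{exactly one of } y,\ y-u,\ y-v \text{ lies in } E.\tag{2}$$

A set $\chi^{-1}(\Sigma)$ satisfies (2) exactly when $\Sigma$ is a transversal. It remains to show that (2) makes $E$ invariant under $\ker\chi$. This is the familiar rigidity of the L-tromino.

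By (2), no two points of $E$ differ by $u$, $v$ or $u-v$. Let $x\in E$. Applying (2) to $y=x+u+v$, $y=x+u-v$ and $y=x+v-u$ gives, in turn,

$$x+(u+v),\quad x+(u-2v),\quad x+(v-2u)\ \in E .$$

The three bracketed vectors sum to zero, so $E$ is invariant under the group they generate. That group contains $u+v=(p,1)$ and $3v=(0,3)$, and hence contains $\ker\chi$. ∎

### 4.3. Proof of Theorem 3

**Suppose there is a Wang tiling.** By Lemma 4 there is an admissible $f:\mathbb Z^2\to W$. Place the copy $K+\langle n,f(n)\rangle$ for every $n$.

In the coordinate $z$, the segment $S_n$ receives one lock, at $f(n)+B\subset[0,p)$. For each $i$ it also receives one key, from the copy indexed by $n+h_i$, at

$$f(n+h_i)+c_i+\{0,1\}.$$

By admissibility, this key exactly fills a hole of index $i$ in the lock. So there are no overlaps.

The uncovered part of $[0,p)$ consists of the unused holes and two end intervals, of even lengths $f(n)$ and $M-f(n)$. Fill these with copies of $D$. Then $K$ and $D$ tile $\chi^{-1}([0,p))$, and Lemma 5 gives a tiling of $\mathbb Z^2$.

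**Suppose $K+R$ and $D+R$ tile $\mathbb Z^2$.** By Lemma 5, $K$ and $D$ tile $E=\chi^{-1}(\Sigma)$ for a transversal $\Sigma$. Translate the tiling so that $0\in E$ and so that, if any copy of $K$ is used, one copy is $K$ itself. This is possible because $0\in K$.

*The copies of $K$ are nearly aligned.* Let $K+x$ and $K+x'$ be copies in the tiling. Then $\Sigma$ contains $\chi(x)+B$ and $\chi(x')+B$. No two elements of $\Sigma$ differ by $p$ or $2p$. By (1), $\chi(x)-\chi(x')$ therefore avoids

$$\{p,2p\}+[-200M,200M]=[M+1,\ 3p-M-1].$$

So it is represented by an integer in $[-M,M]$. Taking $x'=0$ shows that every copy has the form $K+\langle n,z\rangle$ with $|z|\le M$. Since $3M<3p$, it then follows that any two copies satisfy

$$|z-z'|\le M.\tag{3}$$

The copy $K+\langle n,z\rangle$ has its lock inside $S_n$ and its $i$-th key inside $S_{n-h_i}$.

*Every segment contains a lock.* Since $0\in\Sigma$, we have $-p\notin\Sigma$. So the first cell of each segment lies outside $E$, and no copy of $D$ meets two segments. Each segment contains exactly $|\Sigma|=p$ cells of $E$. This number is odd, while keys and copies of $D$ have two cells each. So each segment contains a lock.

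For each $n$ we may therefore choose a copy $K+\langle n,f(n)\rangle$ in the tiling, with $|f(n)|\le M$.

*The function $f$ is admissible.* Let $d=f(n+h_i)-f(n)$. By (3), $|d|\le M$. The $i$-th key of the copy chosen for $n+h_i$ is disjoint from the lock of the copy chosen for $n$. Hence neither $c_i+d$ nor $c_i+d+1$ lies in $B$.

Both numbers lie in $[0,200M]$ and within $M+1$ of $c_i$, so both belong to holes of index $i$. That is, $d$ and $d+1$ both lie in $\Delta_i+\{0,1\}$. Since $\Delta_i\subset4\mathbb Z$, this forces $d\in\Delta_i$. So $f$ is admissible, and Lemma 4 gives a Wang tiling.

This proves the equivalence in Theorem 3. The remaining assertions follow from Input (a), exactly as in Section 3. ∎
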